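# Parahoric Hitchin bases are affine spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Chevalley–Kostant theorem for every parahoric subgroup of the loop group of a complex simple group. The invariant functions on local Higgs fields form a polynomial ring with explicit degrees, compatibly with mass deformation. After passing to an associate parahoric, there is a Kostant section. We deduce that in genus at least two the affinization of every parahoric Hitchin system is an affine space, that the Hitchin map to it is flat, and that all its functions quantize at the critical level.

## 1. Introduction

Kydonakis and Zhao [KZ] construct the mass deformation of a parahoric Hitchin system as a family of symplectic spaces. They do not determine the base of the resulting integrable system. In class $\mathcal S$ theories this base is the Coulomb branch. It is expected to be an affine space, with degrees governed by the dual "Nahm" orbit [CDT].

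The image of the usual Hitchin map can be singular, so the right object is the ring of *all* regular functions. The best previous results are as follows.

* For hyperspecial and Iwahori level, the base and its quantization are classical [RT, FF, BD, F].
* Baraglia and Kamgarpour [BK] computed the Hitchin image for parabolic subgroups of classical groups and $G_2$. It is an affine space except in type $D$, where it can be singular. They constructed a Kostant–Hitchin section in type $A$ and posed the problem of extending it to other types.
* Wang, Wen and Wen proved that the affinization is an affine space for parabolic $SO_{2n}$ [WWW2], and compared the bases in types $B$ and $C$ [WWW1]. Type $D$ is also studied in [BDDP].
* Zhu [Z] bounded the local Hitchin image. Chen and Yi [CY] computed it for parahorics attached to principal gradings.

The preprint [W] states that the parahoric Hitchin image is always an affine space. This conflicts with the singular examples of [BK], and we do not use it.

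We treat all parahorics in all types, including those not contained in a hyperspecial subgroup.

### Notation

Let $G$ be simple and simply connected of rank $r$. Write $\mathfrak t$ for a Cartan subalgebra, $\Phi$ for the roots, $\alpha_i$ for the simple roots (Bourbaki numbering), and $R_k$ for the set of roots of height $k$. Let $\omega_i$ be the fundamental coweights and $\Lambda$ the lattice they span. Put $\rho=\sum\omega_i$ and $\widetilde W=W\ltimes\Lambda$. Let $e=\sum e_{\alpha_i}$ be the principal nilpotent, and let $\chi=(\chi_1,\dots,\chi_r)$ be basic invariants of degrees $d_1\le\dots\le d_r$.

Put $K=\mathbb C((t))$. For $x\in\mathfrak t_{\mathbb R}$, give $t^n\mathfrak g_\alpha$ *depth* $n+\alpha(x)$, and $t^n\mathfrak t$ depth $n$. Let $\mathfrak p_x,\mathfrak u_x,\mathfrak l_x\subset\mathfrak g(K)$ be the parts of depth $\ge0$, $>0$ and $0$. The parahoric subgroup $P_x$ has Lie algebra $\mathfrak p_x$. Its reductive quotient $L_x$ has root system $\Phi_x=\{\alpha:\alpha(x)\in\mathbb Z\}$. Under the pairing $\operatorname{Res}(X,Y)\,dt/t$ we have $\mathfrak u_x=\mathfrak p_x^\perp$.

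The centre $\mathfrak z=\mathfrak z_x\subset\mathfrak t$ of $\mathfrak l_x$ is the space of *masses*. Put $\mathfrak r_x=\mathfrak z\oplus\mathfrak u_x$, and
$$A_x=\mathcal O(\mathfrak r_x)^{P_x},\qquad A_{x,\lambda}=\mathcal O(\lambda+\mathfrak u_x)^{P_x}\quad(\lambda\in\mathfrak z).$$
Here $\mathcal O$ means polynomials in finitely many Laurent coefficients. The ring $A_x$ is graded by polynomial *degree* and by *weight* under loop rotation. The coefficient $\chi_{j,n}$ of $t^n$ in $\chi_j$ has weight $n$ and degree $d_j$. Let $Z_x\subset A_x$ be generated by $\mathfrak z^*$ and the $\chi_{j,n}$.

Call $y$ an *associate* of $x$ if some $y'\in\widetilde Wy$ satisfies $\Phi_{y'}=\Phi_x$ and $y'-x\in\mathfrak z$. This is the affine analogue of two parabolics having conjugate Levi factors.

### Results

**Theorem A.** Every $x$ has an associate $y$ with $0<\alpha_i(y)\le1$ for all $i$, such that the following hold.

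1. $A_x$ is a finite $Z_x$-module and a polynomial ring over $\mathcal O(\mathfrak z)$. Its generators have weights $n\ge1$ and degrees $k\ge2$, and their number in each bidegree is
$$\gamma_y(n,k)=\#\{\alpha\in R_{k-1}:\alpha(y)<n\}-\#\{\alpha\in R_k:\alpha(y)\le n\}.$$
2. $A_x\otimes_{\mathcal O(\mathfrak z)}\mathbb C_\lambda=A_{x,\lambda}$ for every $\lambda$, including $\lambda=0$.
3. $A_x\cong A_y$, and restriction to an affine subspace $\Sigma\subset\mathfrak r_y$ through $e$ is an isomorphism $A_y\cong\mathcal O(\Sigma)$.

If $P_x\subset G[[t]]$ is the preimage of a parabolic with Levi factor $L$, then $y$ is the dominant conjugate of $\rho_L+\epsilon$, for small generic $\epsilon\in\mathfrak z_{\mathbb R}$.

Now let $X$ be a smooth projective curve of genus $g\ge2$ with canonical bundle $\Omega$. Fix a reduced divisor $D=p_1+\dots+p_\ell$, with $\ell\ge1$, and points $x_1,\dots,x_\ell\in\mathfrak t_{\mathbb R}$. They define a parahoric group scheme $\mathcal G$.

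Let $\mathcal M$ be the stack of $\mathcal G$-torsors with a Higgs field lying in $\mathfrak r_{x_i}\,dt/t$ at $p_i$. It maps to $\mathfrak Z=\prod\mathfrak z_{x_i}$, with fibres $\mathcal M_\lambda$ and $\mathcal M_0=T^*\mathrm{Bun}_{\mathcal G}$. This is the family of [KZ] for the zero orbit in the Levi factor, extended over the whole stack. Let $y_i$ be the associate of $x_i$ given by Theorem A.

**Theorem B.** The scheme $\mathcal B=\operatorname{Spec}\mathcal O(\mathcal M)$ is isomorphic over $\mathfrak Z$ to $\mathfrak Z\times\mathbb A^N$, where $N=\dim\mathrm{Bun}_{\mathcal G}$. The map $h:\mathcal M\to\mathcal B$ is flat and surjective, and $\mathcal O(\mathcal M_\lambda)=\mathcal O(\mathcal B_\lambda)$ for every $\lambda$.

The polynomial ring $\mathcal O(T^*\mathrm{Bun}_{\mathcal G})$ has
$$(2k-1)(g-1)\,\#\{j:d_j=k\}+\sum_i c_k(y_i)$$
generators of degree $k\ge2$, where
$$c_k(y)=\sum_{\alpha\in R_{k-1}}\lceil\alpha(\rho-y)\rceil-\sum_{\alpha\in R_k}\lfloor\alpha(\rho-y)\rfloor .$$
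For the associates $x_i=y_i-\rho$, the map $h$ has a section.

Let $\widehat{\mathfrak g}$ be the critical-level central extension of $\mathfrak g(K)$. Its splittings $\sigma$ over $\mathfrak p_x$ form a torsor under $\mathfrak z$. Let $\mathbb M_\sigma$ be the critical-level module induced from the trivial representation of $\sigma(\mathfrak p_x)$.

**Theorem C.** For every $x$ and $\sigma$, the ring $\operatorname{End}_{\widehat{\mathfrak g}}(\mathbb M_\sigma)$ is commutative, and its associated graded ring is $A_{x,0}$. The global sections of the corresponding twisted differential operators on $\mathrm{Bun}_{\mathcal G}$ form a commutative ring with associated graded ring $\mathcal O(T^*\mathrm{Bun}_{\mathcal G})$. Both rings are therefore polynomial.

Section 7 deduces that Langlands dual parabolics have the same base, and proves the formula for $n_v$ predicted in [CDT] for parabolic punctures.

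We do not treat twisted groups or a nonzero nilpotent orbit in the Levi factor. The sections are constructed for an associate of $x$, not necessarily for $x$ itself.

**Method.** We choose the associate $y$ as close to the origin as possible. This forces a Drinfeld–Sokolov type slice to be finite over the Hitchin image. The slice is a local form of the very stable upward flows of Hausel and Hitchin [HH], studied at Iwahori level by González [Go]. At generic mass the problem descends to a Levi subgroup, and finiteness then extends the invariants across the special masses. Only the maximal parahorics need a case analysis, and for parabolics none is needed.

## 2. Slices

In Sections 2–4 we allow $G$ to be semisimple. We use a $W$-invariant norm on $\mathfrak t_{\mathbb R}$, normalized on simple factors so that short coroots have squared length $2$.

An invariant function is torus-invariant, so its weight equals its total depth. Hence each weight space of $A_{x,\lambda}$ is finite-dimensional, and conjugation by $\widetilde W$ preserves both gradings.

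We use Kostant's theorem [K] in the following form. Let $\mathfrak s$ be a complement to $[e,\mathfrak n^-]$ in $\mathfrak b^-$, graded by height. Then the action map $N^-\times(e+\mathfrak s)\to e+\mathfrak b^-$ and the map $\chi:e+\mathfrak s\to\mathbb A^r$ are isomorphisms. Write $\kappa$ for the inverse of the latter.

A point is *regular* if no root vanishes on it. Call $y$ *minimal* if it is strictly dominant and has least norm among the regular points of $\widetilde Wy$. Then $\alpha_i(y)\le1$, since otherwise $y-\omega_i$ would be regular and shorter.

Fix a minimal $y$, so that $e\in\mathfrak u_y$. Put
$$\mathfrak n_y=\mathfrak n^-(K)\cap\mathfrak p_y,\qquad \mathfrak b_y=\mathfrak b^-(K)\cap\mathfrak u_y .$$
The map $\operatorname{ad}e:\mathfrak n_y\to\mathfrak b_y$ is injective. Choose a closed complement $V$ to its image, graded by height and by powers of $t$. Define
$$\Sigma=e+\mathfrak z+V,\qquad \Sigma_\lambda=e+\lambda+V .$$

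Give a coordinate on the part of $V$ in $t^n\mathfrak g$ of height $1-k$ weight $n$ and degree $k$. This degree comes from the action $c\cdot\operatorname{Ad}(c^{-\rho})$ of $c\in\mathbb C^*$, which fixes $e$. So the restriction $A_y\to\mathcal O(\Sigma)$ is bigraded.

Counting dimensions, $V$ has no coordinate of degree $1$ and has $\gamma_y(n,k)$ coordinates of bidegree $(n,k)$. The total number of weight $n\ge1$ is
$$r-\#\{\alpha:\alpha(y)=n\}.\tag{2.1}$$

**Lemma 2.1.** $\mathcal O(\Sigma)$ is a finite $Z_y$-module.

*Proof.* For large $n$, Kostant's theorem shows that the linear parts of the $\chi_{j,n}$ form a basis of the coordinates of weight $n$. So $\mathcal O(\Sigma)$ is a finitely generated $Z_y$-algebra. By the Nullstellensatz and graded Nakayama, it suffices to show that $s\in\Sigma_0$ and $\chi(s)=0$ imply $s=e$.

Kostant's theorem over $K$ gives $s=e^{\operatorname{ad}Y}e$ with $Y\in\mathfrak n^-(K)$. By the Iwasawa decomposition, write $\exp(-Y)=u\dot wp$ with $u\in N^+(K)$, $\dot w\in N_G(T)(K)$ and $p\in P_y$. Put $y'=wy$. Then $\operatorname{Ad}(u^{-1})e\in\mathfrak u_{y'}$. The simple root components of this element are the $e_{\alpha_i}$, so $y'$ is strictly dominant.

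Let $E$ be a fundamental representation with highest weight $\varpi$ and highest vector $v$. Define a valuation on $E\otimes K$ by $\operatorname{val}_y(t^nv_\mu)=n+\mu(y)$ on weight vectors. It is $P_y$-invariant, so
$$\operatorname{val}_y(\exp(Y)v)=\operatorname{val}_y(\dot w^{-1}v)=\varpi(y').$$
The top component of $\exp(Y)v$ is $v$. Hence $\varpi(y')\le\varpi(y)$.

Suppose $Y\notin\mathfrak n_y$. Choose $\beta>0$ of least height with $Y_{-\beta}\notin\mathfrak p_y$, and choose $\varpi$ with $\varpi(\beta^\vee)>0$. The component of $\exp(Y)v$ of weight $\varpi-\beta$ is $Y_{-\beta}v$ plus terms of valuation $\ge\varpi(y)$. Thus $\varpi(y')<\varpi(y)$.

It follows that $y-y'$ is a nonzero nonnegative combination of simple coroots. Then $|y|^2-|y'|^2=(y-y',y+y')>0$, contradicting minimality.

So $Y\in\mathfrak n_y$. If $Y\neq0$, the nonzero component of $s-e$ of greatest height lies in $V\cap[e,\mathfrak n_y]=0$. Hence $Y=0$ and $s=e$. ∎

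Let $s\in\Sigma$. Filtering by height gives $\mathfrak b_y=V\oplus[s,\mathfrak n_y]$. By Kostant's theorem, $\operatorname{ad}s$ maps $\mathfrak n^-(K)$ isomorphically onto the kernel of $d\chi_s$ on $\mathfrak b^-(K)$. Since $\mathfrak b_y^\perp=\mathfrak n^-(K)+\mathfrak p_y$, we obtain
$$\ker(d\chi_s|_V)\cong\{Y\in\mathfrak n^-(K)/\mathfrak n_y:[s,Y]\in\mathfrak u_y\}\cong\bigl(\mathfrak u_y/(V+[s,\mathfrak p_y])\bigr)^*,\tag{2.2}$$
where $*$ denotes the continuous dual.

**Lemma 2.2.** The restrictions $A_{y,\lambda}\to\mathcal O(\Sigma_\lambda)$ and $A_y\to\mathcal O(\Sigma)$ are injective.

*Proof.* The domain $\mathcal O(\Sigma_\lambda)$ is generated over the image of $Z_y$ by finitely many algebraic elements. Choose $s\in\Sigma_\lambda$ at which the derivatives of their minimal equations do not vanish. Then $d\chi_s|_V$ is injective.

By (2.2), the differential of $P_y\times\Sigma_\lambda\to\lambda+\mathfrak u_y$ at $(1,s)$ surjects onto every truncation by depth. So the map to every truncation is dominant, and an invariant vanishing on $\Sigma_\lambda$ is zero. ∎

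Define the *defect* $\tau(y)=\dim\ker(d\chi_e|_V)$. By graded Nakayama, $\mathcal O(\Sigma)$ is generated by $Z_y$ and $\tau(y)$ further coordinates. Let $\mathfrak g_{\ge n}$ and $\mathfrak g_{>n}$ be the sums of the root spaces with $\alpha(y)\ge n$ and $\alpha(y)>n$.

**Lemma 2.3.** We have
$$\tau(y)=\sum_{n\ge1}\dim\frac{\mathfrak g_{>n}}{[e,\mathfrak g_{\ge n}]}=\sum_{n\ge1}\Bigl(\dim(\mathfrak g^e\cap\mathfrak g_{\ge n})-\#\{\alpha:\alpha(y)=n\}\Bigr).$$
In particular, $\tau(y)=0$ if $y=\rho/m$ for a positive integer $m$.

*Proof.* Take $s=e$ in (2.2) and decompose by powers of $t$. Only positive heights contribute. The nonnegative powers of $t$ contribute nothing, because $[e,\mathfrak b^+]=\mathfrak n^+$. The power $t^{-n}$ gives the stated term. For $y=\rho/m$, use that $\operatorname{ad}e$ maps height $k$ onto height $k+1$ for $k\ge0$. ∎

## 3. Maximal parahorics

**Proposition 3.1.** If $\mathfrak z_x=0$, there is a minimal $y\in\widetilde Wx$ for which $A_y\to\mathcal O(\Sigma)$ is an isomorphism.

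We may assume that $\mathfrak g$ is simple. By Lemma 2.2 only surjectivity is needed, and this holds when $\tau(y)=0$. If $x\in\Lambda$, take $y=\rho$. This covers type $A$.

### Classical types

Modulo $\widetilde W$, the point $x$ has $a$ coordinates equal to $\frac12$ and $b=r-a$ coordinates equal to $0$. In types $C$ and $D$, a coweight exchanges $a$ and $b$. The coordinates of the minimal point are $\frac12,\frac32,\dots,a-\frac12$ together with:

* $1,\dots,b$ in type $B$;
* $1,\dots,b$ in type $C$, where $a\ge b$;
* $0,\dots,b-1$ in type $D$, where $a\le b$.

In types $B$ and $C$, the space $\mathfrak g^e$ has as a basis the matrix powers $e^k$, with $k$ odd and $k<2r$. All entries $(i,i+k)$ of $e^k$ are nonzero. Suppose a half-open interval of length $n$ contains $M$ eigenvalues of $y$ on the standard representation. Then $e^k\in\mathfrak g_{\ge n}$ forces $k\ge M$, so
$$\dim(\mathfrak g^e\cap\mathfrak g_{\ge n})\le r-\lfloor M/2\rfloor .$$

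Put $p=\min(n,2b+1)$ and $q=\min(n,2a)$. Choose the interval as follows.

* In type $B$, take $(-n/2,n/2]$, with $M=p+q$.
* In type $C$ with $n\le b$, take $(0,n]$, with $M=2n$.
* In type $C$ with $n>b$, take $(-n/2,n/2]$, with $M=p+q-1$.

Roots with $\alpha(y)=n$ correspond to unordered pairs of eigenvalues with sum $n$, the two being distinct in type $B$. Their number is
$$\lfloor\tfrac{2b+1-p}2\rfloor+\lfloor\tfrac{2a-q}2\rfloor\ \text{ in type }B,\qquad \lceil\tfrac{2b+1-p}2\rceil+\lceil\tfrac{2a-q}2\rceil-\mathbf 1_{n\le b}\ \text{ in type }C.$$
The two numerators are never both odd. So in every case this number equals $r-\lfloor M/2\rfloor$, and $\tau=0$.

In type $D$, write $\mathfrak{so}_{2r}=\mathfrak{so}_{2r-1}\oplus\mathbb C^{2r-1}$, with $e$ and $y$ in the first summand. That summand contributes zero to $\tau$, by type $B$. In the second summand, the kernel of $e$ is a line on which $y$ has eigenvalue $\max(a-\frac12,b-1)$. This is at least $n$ exactly when $n\le b-1$, that is, exactly when $n$ is an eigenvalue. So again $\tau=0$.

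### Exceptional types: the minimal points

Let $a_j$ be the marks of the extended Dynkin diagram, where $\alpha_0$ is the lowest root. Let the vertex $x$ correspond to deleting a node $i$ of mark $m\ge2$, and let $J$ be the set of remaining nodes. Using diagram automorphisms, take $i$ as near the node $0$ as possible. In exceptional types, the type of $\Phi_J$ determines the $\widetilde W$-orbit of the vertex.

Up to $W$, the regular points of this orbit are therefore given by positive integer labels $\alpha_j(y)$, $j\in J$, with $\sum_{j\in J}a_j\alpha_j(y)$ prime to $m$. Indeed, this sum equals $-m\alpha_i(y)$.

The norm increases with each label. Start with all labels equal to $1$, that is, at $\rho_J$. Raising the label $j$ to $2$ adds $(\varpi_j,\varpi_j+2\rho_J)$ to the squared norm, where $\varpi_j$ is the fundamental coweight of $\Phi_J$.

Every prime dividing $m$ divides the Coxeter number $\sum_j a_j$. So if $m$ is a prime power, some label with mark prime to $m$ must be raised, and in each case the label $0$ is a cheapest choice. For $m=6$ in $E_8$, it is cheapest to raise the labels $1$ and $2$. This costs $25/6$, whereas a node of $A_5$ costs at least $35/6$.

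The dominant conjugate of the resulting point has the form $y=(\rho+\nu)/m$, with $\nu\in\Lambda$ dominant. The norm computation gives $|my|=|\rho|$, hence $\nu=0$ and $\tau=0$, for
$$G_2:A_1^2;\quad F_4:A_1C_3,\ A_2^2;\quad E_6:A_1A_5,\ A_2^3;\quad E_7:A_7,\ A_2A_5;\quad E_8:D_8,\ A_8,\ A_3D_5,\ A_4^2 .$$
For example, $A_4^2$ gives $25(20+\frac{24}5)=620=|\rho|^2$. The remaining cases are below; the last two columns are used in the next subsection.

| $\mathfrak g$ | $\Phi_y$ | $m$ | $\lVert my\rVert^2$ | $\nu$ | $\#\Phi_y^+$ | bound |
|---|---|---|---|---|---|---|
| $G_2$ | $A_2$ | 3 | 42 | $2\omega_2$ | 3 | 3 |
| $F_4$ | $B_4$ | 2 | 156 | $\omega_1+\omega_2$ | 16 | 16 |
| $F_4$ | $A_3A_1$ | 4 | 156 | $\omega_1+\omega_2$ | 7 | 7 |
| $E_7$ | $A_1D_6$ | 2 | 228 | $\omega_7$ | 31 | 31 |
| $E_7$ | $A_3^2A_1$ | 4 | 228 | $\omega_7$ | 13 | 13 |
| $E_8$ | $A_7A_1$ | 4 | 806 | $\omega_7+\omega_8$ | 29 | 29 |
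| $E_8$ | $A_1E_7$ | 2 | 806 | $\omega_7+\omega_8$ | 64 | 65 |
| $E_8$ | $A_2E_6$ | 3 | 744 | $2\omega_8$ | 39 | 40 |
| $E_8$ | $A_5A_2A_1$ | 6 | 870 | $\omega_1+\omega_2$ | 19 | 20 |

The norm determines $\nu$ in each row, because the smallest values of $|\rho+\nu|^2$ are each attained once:

* $G_2$: 14, 26, 38, 42.
* $F_4$: 78, 102, 114, 126, 130, 142, 150, 156.
* $E_7$: $399/2$, 228.
* $E_8$: 620, 680, 716, 740, 744, 764, 780, 800, 806, 812, 816, 820, 830, 844, 848, 860, 868, 870.

### Exceptional types: the defect

For each exponent $j$, let $\xi_j$ span the height $j$ part of $\mathfrak g^e$. Let $v_j$ be the least value of $\alpha(\rho+\nu)$ among the roots occurring in $\xi_j$. Lemma 2.3 reads
$$\tau=\sum_j\lfloor v_j/m\rfloor-\#\Phi_y^+ .$$

We need two facts about the supports of the $\xi_j$.

First, consider the parabolic of $E_7$ with Levi type $E_6$. Its nilradical decomposes as $27=17+9+1$ under the principal $\mathfrak{sl}_2$ of $E_6$, with highest vectors in heights $17,13,9$. So $\xi_1,\xi_5,\xi_7,\xi_{11}$ do not lie in the nilradical, and they project nontrivially to $E_6$.

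Second, for $E_7\subset E_8$ we have $56=28+18+10$, with highest vectors in heights $28,23,19$. So $\xi_1,\xi_7,\xi_{11},\xi_{13},\xi_{17}$ project to nonzero multiples of the corresponding vectors of $E_7$.

For the other exponents we use the root tables. Write $c_i$ for the coefficient of $\alpha_i$ in a root of $E_8$. A root of height at most $23$ has $c_7\le2$ and $c_8\le1$. A root of height at most $19$ has $c_1+c_2\le4$. In $F_4$, the vector $\xi_5$ is not a single root vector, and the roots of height $5$ take the values $6,7,8$.

This gives the following upper bounds for $(v_j)$.

| $\mathfrak g,\ \nu$ | bounds for $(v_j)$ |
|---|---|
| $G_2,\ 2\omega_2$ | 1, 9 |
| $F_4,\ \omega_1+\omega_2$ | 1, 7, 10, 16 |
| $E_7,\ \omega_7$ | 1, 5, 7, 10, 11, 14, 18 |
| $E_8,\ \omega_7+\omega_8$ | 1, 7, 11, 14, 18, 22, 26, 34 |
| $E_8,\ 2\omega_8$ | 1, 7, 11, 13, 17, 21, 25, 33 |
| $E_8,\ \omega_1+\omega_2$ | 1, 11, 15, 17, 21, 23, 28, 34 |

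The resulting bound for $\sum\lfloor v_j/m\rfloor$ is the last column of the first table. Hence $\tau=0$ in its first six rows and $\tau\le1$ in its last three.

### The last three cases

In these cases $\gamma_y(6/m,6)$ is the multiplicity of $5$ as an exponent of the Levi subsystem $\nu^\perp$. That subsystem is $E_6$, $E_7$ or $A_6$, so the multiplicity is $1$. Let $u$ be the corresponding coordinate. No $\chi_j$ has degree $6$ and $\tau\le1$, so $\mathcal O(\Sigma)=Z_y[u]$.

The depth $1/m$ quotient of $\mathfrak u_y$ is, up to duals, the $L_y$-module $2\otimes56$, $3\otimes27$ or $6\otimes3\otimes2$. A sextic invariant of this module gives an element $f\in A_y$ of bidegree $(6/m,6)$. Such invariants exist:

* The module $2\otimes56$ belongs to a symmetric pair with restricted Weyl group $F_4$. Its sextic invariants therefore form a two-dimensional space.
* For $3\otimes27$, let $\phi$ be a linear map from $\mathbb C^3$ to the Albert algebra. The adjoint $\phi(z)^\#$ is a quadratic form in $z$ with values in $27^*$. Contract three copies of it with the invariant symmetric trilinear forms on $27^*$ and on ternary quadratic forms. At $\phi(z)=\operatorname{diag}(z_1,z_2,z_3)$ the result is a nonzero multiple of the mixed discriminant of $z_2z_3,z_1z_3,z_1z_2$, which is nonzero.
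* For $6\otimes3\otimes2$, take the $6\times6$ determinant.

An element of $Z_y$ of bidegree $(6/m,6)$ is a multiple of $\chi_{1,1}^3$ if $m=2$, and is zero otherwise. So we may choose $f\notin Z_y$. Write $f|_\Sigma=cu+z$ with $c\in\mathbb C$ and $z\in Z_y$. Lemma 2.2 gives $c\ne0$. Thus $u$ lies in the image of $A_y$, which proves Proposition 3.1. ∎

## 4. Proof of Theorem A

Let $H$ be the Levi subgroup of $G$ centralizing $\mathfrak z$. Its Lie algebra has centre $\mathfrak z$. Put
$$\delta=\prod_{\alpha\notin\Phi_H}\alpha|_{\mathfrak z},\qquad \mathfrak z^\circ=\{\delta\neq0\},\qquad \mathfrak u^H_x=\mathfrak u_x\cap\mathfrak h(K).$$
Let $A_x^H$ be the ring of functions on $\mathfrak u_x^H$ invariant under the parahoric subgroup of $H(K)$ at $x$.

**Lemma 4.1.** Every element of $\mathfrak z^\circ+\mathfrak u_x$ is $P_x$-conjugate into $\mathfrak z^\circ+\mathfrak u_x^H$. Restriction gives $A_x[1/\delta]=\mathcal O(\mathfrak z^\circ)\otimes A^H_x$, and $A_{x,\lambda}=A_x^H$ for $\lambda\in\mathfrak z^\circ$.

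*Proof.* Write $\mathfrak u_x=\mathfrak u_x^H\oplus\mathfrak q$, where $\mathfrak q$ involves the roots outside $H$. Consider
$$\mathfrak q\times\mathfrak z^\circ\times\mathfrak u^H_x\to\mathfrak z^\circ+\mathfrak u_x,\qquad (Y,\lambda,\xi)\mapsto e^{\operatorname{ad}Y}(\lambda+\xi).$$
Its component of depth $d>0$ is $\xi_d+[Y_d,\lambda]$ plus a polynomial in components of smaller depth. So it is an isomorphism. Every element of $P_x$ is a product of an element of $\exp\mathfrak q$ and an element of the parahoric of $H(K)$. The statements about invariants follow. ∎

**Choice of $y$.** Decompose $\mathfrak t=\mathfrak t'\oplus\mathfrak z$ orthogonally. The projection $x'$ of $x$ to $\mathfrak t'$ is a vertex for $[H,H]$. Since $H$ is a Levi subgroup, $\Lambda$ projects onto the coweight lattice $\Lambda'$ of $[H,H]$.

Choose $y_0\in x'+\Lambda'$ that is $W_H$-conjugate to the point given by Proposition 3.1. Put $y=y_0+\epsilon$, with $\epsilon\in\mathfrak z_{\mathbb R}$ small and generic. Then $y$ is a regular associate of $x$.

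Let $\mu=\mu'+\mu''\in\Lambda$ be such that $y+\mu$ is regular. Then $|y_0+\mu'|\ge|y_0|$, by the choice of $y_0$. Also $|\epsilon+\mu''|\ge|\epsilon|$, because $\mu''$ lies in a fixed lattice and $\epsilon$ is small. So the dominant conjugate of $y$ is minimal. We replace $y$ by it, conjugating $H$ and $\mathfrak z$ accordingly. In the parabolic case, $H=L$ and we may take $y_0=\rho_L$.

**Proposition 4.2.** For this $y$, we have $A_y=\mathcal O(\Sigma)$, and $A_{y,\lambda}=\mathcal O(\Sigma_\lambda)$ for every $\lambda$.

*Proof.* Apply Proposition 3.1 and (2.1) to $[H,H]$, and add the central factor $t\mathfrak z[[t]]$. This shows that $A_y^H$ is a polynomial ring with $r-\#\{\alpha:\alpha(y)=n\}$ generators of weight $n$. By (2.1), the same holds for $\mathcal O(\Sigma_\lambda)$.

In each weight, $A_y[1/\delta]\to\mathcal O(\Sigma)[1/\delta]$ is therefore a map of free $\mathcal O(\mathfrak z^\circ)$-modules of the same finite rank. It is injective on every fibre, by Lemmas 4.1 and 2.2. Hence it is an isomorphism.

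So every $f\in\mathcal O(\Sigma)$ is the restriction of a unique $\tilde f\in A_y[1/\delta]$. By Lemma 2.1, $\tilde f$ is integral over $Z_y\subset\mathcal O(\mathfrak r_y)$. The ring $\mathcal O(\mathfrak r_y)$ is normal, so $\tilde f$ is regular. Thus $A_y=\mathcal O(\Sigma)$.

It follows that $A_{y,\lambda}\to\mathcal O(\Sigma_\lambda)$ is surjective for every $\lambda$. It is injective by Lemma 2.2. ∎

**Lemma 4.3 (wall-crossing).** For associates $x$ and $x^\sharp$, there is a bigraded isomorphism $A_x\cong A_{x^\sharp}$ respecting the masses and the $\chi_{j,n}$. There are compatible isomorphisms
$$A_{x,\lambda}\cong A_{x^\sharp,\lambda},\qquad (\mathcal O(\mathfrak r_x)/f)^{P_x}\cong(\mathcal O(\mathfrak r_{x^\sharp})/f)^{P_{x^\sharp}}\quad(0\ne f\in A_x).$$

*Proof.* After conjugating, we have $\Phi_{x^\sharp}=\Phi_x$ and $x^\sharp-x\in\mathfrak z$. Along the segment joining them, the parahoric changes at finitely many points. So we may assume that $x$ and $x^\sharp$ lie just on either side of a point $v$. Then $P_x$ and $P_{x^\sharp}$ are the preimages in $P_v$ of parabolics $Q,Q^\sharp\subset L_v$ with the same Levi factor.

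Consider the generalized Grothendieck family
$$Y_Q=L_v\times^Q(\mathfrak z+\mathfrak n_Q)\longrightarrow\mathfrak z\times\mathfrak l_v .$$
This map is proper. Over a dense open subset of $\mathfrak z$ it is an isomorphism onto $\{(\lambda,\xi):\xi\in L_v\lambda\}$. So $R=\mathcal O(Y_Q)$ is the coordinate ring of the normalization of the closure of this set. In particular, $R$ is canonically independent of $Q$.

Grauert–Riemenschneider vanishing gives $H^{>0}(T^*(L_v/Q),\mathcal O)=0$. Filter functions by their degree along the fibres of the affine bundle $Y_Q\to\mathfrak z\times L_v/Q$. The vanishing then gives $H^{>0}(Y_Q,\mathcal O)=0$ and $\mathcal O(Y_{Q,\lambda})=R\otimes\mathbb C_\lambda$.

Finally, $P_v\times^{P_x}\mathfrak r_x=Y_Q\times_{\mathfrak l_v}\mathfrak p_v$. Put $\widetilde R=R\otimes_{\mathcal O(\mathfrak l_v)}\mathcal O(\mathfrak p_v)$. The three rings in the statement are the $P_v$-invariants of $\widetilde R$, of $\widetilde R\otimes\mathbb C_\lambda$ and of $\widetilde R/f$. None of these depends on $Q$. ∎

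Theorem A follows from Lemma 2.1, Proposition 4.2 and Lemma 4.3.

## 5. Proof of Theorem B

We use the following known facts.

* The stack $\mathrm{Bun}_{\mathcal G}$ is smooth and connected [He], of dimension $N=(g-1)\dim G+\sum_i\#(\Phi^+\setminus\Phi_{x_i})$.
* For $d>0$, the locus of torsors with $d$-dimensional automorphism group has codimension greater than $d$ [BKV, §3].
* The nilpotent cone in $T^*\mathrm{Bun}_{\mathcal G}$ has dimension at most $N$ [BKV, §3].

As noted in [BKV, §1.1], the proofs there apply to any number of marked points. Below, $\Theta$ denotes either $\mathfrak Z$ or a single point of $\mathfrak Z$.

**Step 1: the total space.** Let $\mathcal N$ be defined like $\mathcal M$, but with Higgs fields in $\mathfrak p_{x_i}\,dt/t$. Work on a smooth affine chart of $\mathrm{Bun}_{\mathcal G}$ on which the residual torsors are trivial. There $\mathcal N$ is the kernel of a map $E^0\to E^1$ of trivial vector bundles computing the cohomology of the sheaf of Higgs fields, and the residue map extends linearly to $E^0$.

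The resulting map $E^0\to\mathbb A^{\operatorname{rk}E^1}\times\prod\mathfrak l_{x_i}$ has as its zero fibre the pullback of $T^*\mathrm{Bun}_{\mathcal G}$. This has the expected dimension, by the codimension estimate. By scaling and semicontinuity, so does every fibre. Hence the map is flat.

Consequently $\mathcal N\to\prod[\mathfrak l_{x_i}/L_{x_i}]$ is flat, and $\mathcal M_\Theta$ is a local complete intersection of pure dimension $2N+\dim\Theta$. Over the torsors with finite automorphism group, $\mathcal M_\Theta$ is an affine bundle. The rest has smaller dimension, again by the codimension estimate. So $\mathcal M_\Theta$ is integral.

**Step 2: the candidate base.** Put $\mathcal H=\bigoplus_jH^0(X,\Omega(D)^{d_j})$. At $p_i$, expand $a\in\mathcal H$ as $a_j=\sum_{n\ge0}a^{(i)}_{j,n}t^n(dt/t)^{d_j}$. Define
$$\mathcal B\subset\mathcal H\times\prod_i\operatorname{Spec}A_{x_i}$$
by the equations $a^{(i)}_{j,n}=\chi^{(i)}_{j,n}$. Evaluating the local invariants gives $h:\mathcal M\to\mathcal B$. We will show that this is the affinization map.

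Identify $A_{x_i}$ with $\mathcal O(\Sigma_i)$. For $n$ greater than some $n_0$, the $\chi_{j,n}$ may be used as the coordinates of weight $n$, so those equations only eliminate variables. Finitely many equations in finitely many variables remain, and they are homogeneous for the degree.

We claim their differentials at the origin are independent, even with the masses fixed. Since $\alpha(y_i)\le\operatorname{ht}\alpha$ for $\alpha>0$, the lattice $\mathfrak b_{y_i}$ contains the whole height $1-k$ part of $t^n\mathfrak g$ when $n\ge k$. So $d\chi_e(V_i)$ contains all the coordinate directions $(j,n)$ with $n\ge d_j$. On the other hand, $\mathcal H$ surjects onto the coefficients with $n<d_j$, because $H^1(X,\Omega^{d_j})=0$. This proves the claim.

In a positively graded polynomial ring, homogeneous elements with independent linear parts belong to a system of free generators. Hence $\mathcal B$ is the product of $\mathfrak Z$ and an affine space.

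Put $m_k=\#\{j:d_j=k\}=\#R_{k-1}-\#R_k$. The number of coordinates of degree $k\ge2$ on $\mathcal B_0$ is
$$m_k\bigl((2k-1)(g-1)+k\ell\bigr)+\sum_i\sum_{n\ge0}\bigl(\gamma_{y_i}(n,k)-m_k\bigr).$$
The inner sum equals $\sum_{R_k}\lceil\alpha(y_i)\rceil-\sum_{R_{k-1}}(\lfloor\alpha(y_i)\rfloor+1)$. This gives the formula in Theorem B. Since $\sum_kc_k(y)=\#(\Phi^+\setminus\Phi_y)$, we get $\dim\mathcal B_0=N$.

The same computation shows that the image of $T_0\mathcal B_0$ in $\mathcal H$ contains $\bigoplus_jH^0(X,\Omega^{d_j})$. So for general points $q,q'\in X$, the $2r$ functions $a_j(q),a_j(q')$ are part of a coordinate system on $\mathcal B_\Theta$. Let $\Delta_q\subset\mathcal B_\Theta$ be the hypersurface where $a(q)$ is not regular semisimple. Then $\Delta_q$ and $\Delta_{q'}$ have no common component.

**Step 3: flatness.** The fibre $h^{-1}(0)$ lies in the nilpotent cone. By scaling and semicontinuity, all fibres of $h$ have dimension at most $N$. The source is Cohen–Macaulay and the target is smooth, so $h$ is flat. Its image is open, stable under scaling, and contains the origin. So $h$ is surjective.

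It remains to prove that $\mathcal O(\mathcal M_\Theta)=\mathcal O(\mathcal B_\Theta)$.

**Step 4: changing the parahorics.** Cross a wall $v$ at one marked point, as in Lemma 4.3. Form $\mathcal N$ with the parahoric $P_v$ at that point, keeping the residue conditions at the other points. On the two sides of the wall, $\mathcal M_\Theta$ is the pullback to this stack of $[Y_Q/L_v]$ or $[Y_{Q^\sharp}/L_v]$, or of their fibres at $\lambda$.

By Step 1 and flat base change, the two direct images of the structure sheaf agree, compatibly with the maps to $\mathcal B$. So $\mathcal O(\mathcal M_\Theta)$ is unchanged. Conjugating a parahoric inside $G(K)$ does not change the stack at all. We may therefore assume that $x_i=y_i-\mu_i$ with $\mu_i\in\Lambda$. Then $\mathfrak r_{x_i}=\operatorname{Ad}(t^{\mu_i})\mathfrak r_{y_i}$.

**Step 5: sections.** For $a\in\mathcal H$, Kostant's section defines a Higgs field $\kappa(a)$ on the $T_{\rm ad}$-bundle $\Omega(D)^{-\rho}$. Choose a dominant $\mu\in\Lambda$ such that
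$$\mu+\sum_i\mu_i-(2g-2+\ell)\rho$$
lies in the coroot lattice. Modify the bundle by $\mu_i$ at $p_i$ and by $\mu$ at $q$. Its degree is now the displayed element, so it lifts to a $T$-bundle. In local frames the field is $\operatorname{Ad}(t^{\mu_i})\kappa(a)$ at $p_i$ and $\operatorname{Ad}(t^\mu)\kappa(a)$ at $q$.

A point of $\mathcal B$ consists of $a$ and points $s_i\in\Sigma_i$. By Kostant's theorem, $s_i=\operatorname{Ad}(n_i)\kappa(a)$ for a unique $n_i\in N^-(K)$, which depends algebraically on the point. Reglue at $p_i$ by $t^{\mu_i}n_it^{-\mu_i}\in G(K)$, using Beauville–Laszlo gluing. The field becomes $\operatorname{Ad}(t^{\mu_i})s_i\in\mathfrak r_{x_i}$.

Over $\mathcal B_\Theta\setminus\Delta_q$, pass to the finite étale $W$-cover on which $a(q)$ lifts to $\mathfrak t$. By Hensel's lemma, the expansion of $a$ at $q$ lifts to some $\xi(t)\in\mathfrak t[[t]]$. Then $\kappa(a)$ is $N^-[[t]]$-conjugate to $e+\xi(t)$. Regluing at $q$ in the same way turns the field into $\operatorname{Ad}(t^\mu)(e+\xi(t))$, which has no pole because $\mu$ is dominant.

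Thus $h$ has a section over a finite étale cover of $\mathcal B_\Theta\setminus\Delta_q$. If every $\mu_i=\rho$, we may take $\mu=0$ and do nothing at $q$. This gives the section asserted in Theorem B.

**Step 6: all functions come from $\mathcal B$.** Let $f\in\mathcal O(\mathcal M_\Theta)$. We first show that $f$ takes only countably many values on a fibre of $h$ outside $\Delta_q$.

Tori over $\mathbb C(X)$ have trivial $H^1$, and $G$-torsors over $\mathbb C(X)$ are trivial. So all Higgs torsors in such a fibre are generically isomorphic to the trivial torsor with one fixed rational Higgs field $\varphi_0$.

The $\mathcal G$-torsors with a generic trivialization are covered by countably many projective families. To see this, conjugate the $x_i$ into the closed fundamental alcove, and use the ind-projective Beilinson–Drinfeld Grassmannians of $G$ with Borel reductions at the $p_i$. In each family, the condition that $\varphi_0$ define a point of the given fibre is closed. A regular function on a projective variety takes finitely many values, so $f$ takes countably many values on the fibre.

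Hence $(h,f)$ is not dominant, and $f$ is algebraic over $F=\mathbb C(\mathcal B_\Theta)$. Pull its minimal equation back along the section of Step 5. This embeds $F(f)$ in an extension of $F$ unramified outside $\Delta_q$. The same holds for $q'$, so $F(f)/F$ is unramified in codimension one.

By purity of the branch locus and the simple connectedness of affine space, $f\in F$. Faithful flatness of $h$ then gives $f\in\mathcal O(\mathcal B_\Theta)$. ∎

## 6. Proof of Theorem C

The Feigin–Frenkel theorem [FF; BD, §3.7] says that each $\chi_{j,n}$ is the symbol of a central element of the completed enveloping algebra at the critical level. We must also quantize the invariants that are only algebraic over the $\chi_{j,n}$. Write $A=A_x$, $\mathfrak p=\mathfrak p_x$ and $\mathcal R=\mathcal O(\mathfrak r_x)$.

**Lemma 6.1.** The $A$-module $H^1(\mathfrak p,\mathcal R)$ is torsion-free.

*Proof.* By the long exact sequence, it suffices to show that $(\mathcal R/\pi)^{P_x}=A/\pi$ for every irreducible $\pi\in A$. By Lemma 4.3 we may take $x=y$.

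The prime factors of $\pi$ in $\mathcal R$ are semi-invariant, since $P_y$ is connected. By Lemma 4.1 they do not vanish identically on $\mathfrak z+\mathfrak u^H_y$, on which the torus $\exp\mathfrak z$ acts trivially. A character of $P_y$ trivial on this torus is trivial. So the factors lie in $A$, and $\mathcal R/\pi$ is a domain.

Let $b\in(\mathcal R/\pi)^{P_y}$. Fix a regular semisimple value $a\in K^r$ of $\chi$. The elements of $\mathfrak g(K)$ with this value form a single $G(K)$-orbit. So on this fibre $b$ defines a regular function on a closed subset of the ind-projective variety $G(K)/P_y$, and it takes countably many values.

It follows that $b$ is algebraic over $A/\pi$. Suppose not, and choose a countable algebraically closed field of definition $k_0$. There are uncountably many embeddings of $\mathcal R_{k_0}/\pi$ in $\mathbb C$ that agree on $A_{k_0}/\pi$ and differ on $b$. They give points with a common value of $\chi$. This value is regular semisimple, since the $\chi_{j,n}$ with $n\gg0$ remain algebraically independent modulo $\pi$. This contradicts the previous paragraph.

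Restriction to $\Sigma$ is a retraction $\mathcal R/\pi\to A/\pi$. After subtracting an element of $A/\pi$, we may assume it kills $b$. An equation of least degree for $b$ then has zero constant term. Since $\mathcal R/\pi$ is a domain, $b=0$. ∎

Let $c$ be the critical cocycle, and fix a splitting $X\mapsto X+\sigma_0(X)$ over $\mathfrak p$. Let $U$ be the $\mathcal O(\mathfrak z)[\hbar]$-algebra generated by $\mathfrak g(K)$, with relations
$$XY-YX=\hbar[X,Y]+\hbar^2c(X,Y).$$
Let $I$ be the left ideal generated by the elements $\widetilde X=X+\hbar\sigma_0(X)-\langle\lambda,X\rangle$ for $X\in\mathfrak p$, where $\lambda$ is the universal mass. Put $\mathbb M=U/I$.

By the PBW theorem, $\mathbb M$ is $\hbar$-torsion-free and $\mathbb M/\hbar=\mathcal R$. Give $\hbar$, $\mathfrak z^*$ and $\mathfrak g(K)$ degree one. The Lie algebra $\mathfrak p$ acts on $U$ and $\mathbb M$ by the degree-preserving operators $\partial_X=\hbar^{-1}\operatorname{ad}X$. On $\mathbb M$ we have $\widetilde Xm=\hbar\,\partial_Xm$. Put
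$$\mathcal A_k=\{m\in\mathbb M:\partial_Xm\in\hbar^k\mathbb M\text{ for all }X\in\mathfrak p\}.$$

We show by induction that $\mathcal A_k\to A$ is surjective. This is clear for $k=1$. Assume it for $k$, and define the obstruction
$$o(m)=[\hbar^{-k}\partial m\bmod\hbar]\in H^1(\mathfrak p,\mathcal R),\qquad m\in\mathcal A_k .$$
Repeated use of the inductive hypothesis gives $\mathcal A_k\cap\hbar\mathbb M=\hbar\mathcal A_k+\hbar^k\mathbb M$. The map $o$ vanishes on both summands, so it descends to $A$.

It is a derivation. Indeed, let $a,b\in U$ represent elements of $\mathcal A_k$. The image of $Ib$ in $\mathbb M$ lies in $\hbar^{k+1}\mathbb M$. So the identity $\partial(ab)=(\partial a)b+a\,\partial b$ gives $ab\in\mathcal A_k$ and $o(ab)=b\,o(a)+a\,o(b)$.

By the Feigin–Frenkel theorem, $o$ vanishes on $Z_x$. Since $A$ is algebraic over $Z_x$, the values of $o$ are torsion. Lemma 6.1 gives $o=0$. So each element of $\mathcal A_k$ can be corrected by an element of $\hbar^k\mathbb M$ to lie in $\mathcal A_{k+1}$. This completes the induction.

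An element of $\mathcal A_k$ of degree less than $k$ is invariant. Hence the algebra $\mathcal A=\mathbb M^{\mathfrak p}$ satisfies $\mathcal A/\hbar\mathcal A=A$.

This algebra is commutative. If all commutators lie in $\hbar^k\mathcal A$, then $\hbar^{-k}[\ ,\ ]$ induces a biderivation of the domain $A$. It vanishes when either argument is in $Z_x$, so it is zero. Thus all commutators lie in $\bigcap_k\hbar^k\mathcal A=0$.

Now specialize $\hbar=1$ and fix the mass. This gives an algebra map $\mathcal A\to\operatorname{End}(\mathbb M_\sigma)^{\rm op}$, and every $\sigma$ arises in this way. Symbols of endomorphisms lie in $A_{x,0}$. By Theorem A(2), the image of $\mathcal A$ already supplies all of $A_{x,0}$. This proves the local statement.

For the global statement, localization [BD, §1.2] gives a filtered algebra map from $\bigotimes_i\operatorname{End}(\mathbb M_{\sigma_i})^{\rm op}$ to the global twisted differential operators. It is compatible with symbols, and symbols of global operators lie in $\mathcal O(T^*\mathrm{Bun}_{\mathcal G})=\mathcal O(\mathcal B_0)$. By Step 2 of Section 5, this ring is generated by the $A_{x_i,0}$, since an element of $\mathcal H$ is determined by its expansion at $p_1$. So the map is surjective on associated graded rings, and the global statement follows. ∎

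## 7. Parabolic structures

Suppose that $P_x$ is the preimage of a parabolic subgroup of $G$ with Levi factor $L$.

**Corollary 7.1 (Langlands duality).** The bigraded ring $A_x$, with its masses and its elements $\chi_{j,n}$, depends only on $(\mathfrak t,W,W_L)$. Consequently, Langlands dual Lie algebras with corresponding parabolics have isomorphic mass-deformed Hitchin bases.

*Proof.* By Theorem A, the ring $A_x$ is normal and finite over $Z_x$. So it is the integral closure of $Z_x$ in $A_x[1/\delta]$. By Lemma 4.1 and [RT], the latter is the ring of functions of
$$(\lambda,\xi)\in\mathfrak z^\circ\times(\mathfrak t/W_L)[[t]].$$
In these terms, $\chi_{j,n}$ is the coefficient of $t^n$ in $\chi_j(\lambda+t\xi)$. These data depend only on $(\mathfrak t,W,W_L)$, and they determine $\mathcal B$ by Step 2 of Section 5. An invariant form identifies the data for dual Lie algebras. ∎

**Corollary 7.2 (central charge).** Let $\mathfrak g$ be simply laced. Let $\eta$ be the dominant neutral element of a principal $\mathfrak{sl}_2$-triple of $L$. Then
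$$\sum_k(2k-1)c_k(y)=8|\rho|^2-4(\rho,\eta)-\tfrac12(\dim\mathfrak g^\eta-r).$$
This is the local contribution to $n_v$ predicted in [CDT] for the Nahm orbit that is principal in $L$.

*Proof.* We have $y=\eta/2+\epsilon$. Put $z_\alpha=\alpha(\rho-y)$. The left side equals
$$\sum_{\alpha>0}(\lceil z_\alpha\rceil+\lfloor z_\alpha\rfloor)+2\sum_{\alpha\in\Phi^+\setminus\Phi_y}\operatorname{ht}\alpha .$$
The positive roots of $\Phi_y$ sum to $\eta$, so the second term is $4|\rho|^2-2(\rho,\eta)$.

Each summand of the first term is $\alpha(2\rho-\eta)$, with a correction $-\operatorname{sgn}\alpha(\epsilon)$ when $\alpha(\eta)$ is even. Since $\epsilon$ commutes with the $\mathfrak{sl}_2$-triple, the corrections cancel for each positive value of $\alpha(\eta)$. Each positive root with $\alpha(\eta)=0$ contributes the correction $-1$. So the first term is $4|\rho|^2-2(\rho,\eta)-\frac12(\dim\mathfrak g^\eta-r)$. ∎

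**Example.** Take $\mathfrak g=\mathfrak{so}_{10}$ with Levi subalgebra $\mathfrak{gl}_4\oplus\mathfrak{so}_2$. Then
$$y=(\tfrac32+\epsilon,\ \tfrac32-\epsilon,\ \tfrac12+\epsilon,\ \tfrac12-\epsilon,\ \epsilon').$$
The generators of $A_{x,0}$ have degrees $2,3$ in weight one, $2,4,5$ in weight two, and $2,4,5,6$ in weight three. In each higher weight they have degrees $2,4,5,6,8$. The cubic generator is not a polynomial in the Hitchin coefficients, since $\mathfrak{so}_{10}$ has no invariant of degree $1$ or $3$. Theorem C quantizes it nonetheless.
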